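\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\ii}{\mathbf{i}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Stability and isoperimetry in projective spaces]{Stable hypersurfaces and isoperimetry in complex and quaternionic projective spaces}
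\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $n\geq 3$, geodesic balls are the only solutions of the isoperimetric problem in $\C P^n$ up to one fifth of the total volume, and in $\Hq P^n$ up to one quarter. This proves the conjecture of Berger, Burago--Zalgaller and Ros on a range of volumes that does not shrink with the dimension. The main step is to show that a stable hypersurface whose constant mean curvature exceeds an explicit value is a geodesic sphere. That value is optimal for $n\geq 4$. To prove these results, we reduce stability to inequalities between three Hermitian matrices attached to the hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold. A region of $M$ is \emph{isoperimetric} if it has least perimeter among the regions of its volume. The boundary of such a region has constant mean curvature, and it is \emph{stable}: the second variation of area is non-negative on deformations that preserve the enclosed volume. So one way to find the isoperimetric regions is to produce negative variations on all hypersurfaces outside a short list.

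In a symmetric space, negative variations are often found among the coordinates of a vector-valued function, because the sum of the second variations over all coordinates can be computed. For minimal hypersurfaces this leads to the index bounds of Savo \cite{Savo} in spheres, of Ambrozio, Carlotto and Sharp \cite{ACS} in the compact rank one symmetric spaces, and of Mendes and Radeschi \cite{MR} in all compact symmetric spaces. Those bounds depend on the first Betti number, and do not identify the hypersurfaces of lowest index. In projective spaces, the isoperimetric ones are expected to be as follows (see \cite{Berger, BZ, Ros}, and \cite[Conjecture 1.1]{Viana}).

\begin{conjecture}[Berger, Burago--Zalgaller, Ros]
The isoperimetric regions of $\K P^n$, for $\K=\R,\C,\Hq$, are tubes around projective subspaces $\K P^k$, the case $k=0$ being that of geodesic balls.
\end{conjecture}

For $\K=\R$, Ritor\'e and Ros \cite{RR} settled the case $n=3$, and higher dimensions are the subject of Viana's article \cite{Viana}, which builds on the classification of minimal hypersurfaces of index one by do Carmo, Ritor\'e and Ros \cite{dCRR}. For $\K=\C,\Hq$, the stable geodesic spheres were determined by Barbosa, do Carmo and Eschenburg \cite{BdCE}, and the index of the minimal tubes was computed by Ram\'irez Luna \cite{RL}. It follows from the work of Nardulli \cite{Nardulli} that balls are isoperimetric below some volume, which depends on $n$ and is not explicit (see \cite{GO} for a recent application). We are not aware of any other range of volumes in which the conjecture is known for $\K=\C,\Hq$ and $n\geq3$. The non-compact duals are treated in a recent preprint of Kalaj \cite{Kalaj}.

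We assume throughout that $n\geq 3$, so that there are tubes other than balls and their complements. Our main result is:

\begin{maintheorem}
\label{MT:iso}
Let $\Omega$ be a set of finite perimeter in $M=\K P^n$. Suppose that
\[ \vol(\Omega)\leq \tfrac15\vol(M)\ \text{ if }\K=\C,\qquad \vol(\Omega)\leq \tfrac14\vol(M)\ \text{ if }\K=\Hq. \]
Then the perimeter of $\Omega$ is at least that of a geodesic ball of the same volume. Equality holds only if $\Omega$ is a geodesic ball, up to a null set.
\end{maintheorem}

Passing to complements, this proves the conjecture for two fifths of all volumes in $\C P^n$, and for half of all volumes in $\Hq P^n$. We do not prove it for the remaining, intermediate volumes. Balls cannot be the answer for all of those. For instance, a numerical comparison shows that for large $n$ they are beaten in $\C P^n$ by tubes around $\C P^1$ from about $0.36\vol(M)$ on.

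Theorem \ref{MT:iso} comes from a classification of stable hypersurfaces. Let $q=\dim_\R\K$, and put
\begin{equation}
\label{E:h0}
h_0=2\max\left\{1,\ \sqrt{\frac{q(n-1)-1}{2q+1}}\right\}.
\end{equation}

\begin{maintheorem}
\label{MT:stable}
Let $\Sigma$ be a closed, immersed, two-sided, stable hypersurface of $\C P^n$ or $\Hq P^n$ with constant mean curvature $h>h_0$. Then $\Sigma$ is a geodesic sphere. For $n\geq 4$ the bound is optimal: there is a stable tube around $\K P^1$ with $h=h_0$.
\end{maintheorem}

Symmetrization turns Theorem \ref{MT:iso} into a sharp Faber--Krahn inequality:

\begin{maincorollary}
\label{MC:FK}
Let $\Omega\subset \K P^n$ be a domain satisfying the volume bound of Theorem \ref{MT:iso}. Then its first Dirichlet eigenvalue is at least that of a geodesic ball of the same volume.
\end{maincorollary}

To prove Theorem \ref{MT:stable} we lift $\Sigma$ to the unit sphere of $\K^{n+1}$, with position vector $x$ and unit normal $N$. Up to normalization, the virtual immersion of \cite{MR} sends $N$ to the matrix $Nx^*-xN^*$, whose entries are Jacobi fields. Our variations are instead the entries of $Nx^*$ and $NN^*$. Their real analogues go back to \cite{dCRR} and are also used in \cite{Viana}, although we use no result of these two articles. Over $\C$ and $\Hq$ the Hopf fibres contribute extra terms to the second variation, and these turn out to form a square with the favourable sign (Proposition \ref{P:square}).

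The argument then depends on the signature of the Hermitian matrix $G=\int Nx^*$. On the tube around $\K P^k$ this matrix has $k+1$ positive eigenvalues. We show that a single positive eigenvalue forces $\Sigma$ to be a sphere when $h>h_0$, and that two positive eigenvalues force $h\leq h_0$. Finally, the differential inequality of Bavard and Pansu \cite{BP} for the isoperimetric profile converts the threshold for $h$ into a threshold for the volume.

\subsection*{Conventions}
From now on $\K$ is $\C$ or $\Hq$, and $M=\K P^n$ has sectional curvatures in $[1,4]$. We use the integers
\[ p=q-1,\qquad m=q(n+1)-2,\qquad \mu=m+1,\qquad l=\mu-2q. \]
Thus $\dim M-1=\mu-q$ and $\Ric=m+2p$. Since $n\geq3$, we have $\mu\geq 4q-1$ and $l\geq 2q-1$. The mean curvature $h$ is the trace of the shape operator $A=-\nabla N$, and on the boundary of a region $N$ points inward. Integrals over a hypersurface are taken with respect to the area measure \emph{normalized to have total mass one}.

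Scalars act on $\K^{n+1}$ from the right, $x^*$ is the conjugate transpose, and $\scal{x,y}=\operatorname{Re}x^*y$. For a matrix over $\K$, the symbol $\tr$ denotes the real part of the trace. We write $\ii_1,\ldots,\ii_p$ for the standard imaginary units.

\section{Hopf lifts and their fundamental equations}

Let $\Sigma\to M$ be a two-sided hypersurface of constant mean curvature and finite area. Put
\[ \sigma=|A|^2+\Ric(N,N),\qquad \bar\sigma=\int\sigma,\qquad Q(\varphi)=\int|\nabla\varphi|^2-\sigma|\varphi|^2 . \]
If $\varphi$ is vector-valued, then $Q(\varphi)$ is the sum of the values of $Q$ on its real coordinates. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{E:umbilic}
\bar\sigma\geq m+2p+\frac{h^2}{\mu-q}.
\end{equation}

Isoperimetric regions exist for every volume. The boundary of such a region is a smooth hypersurface of constant mean curvature away from a closed set of Hausdorff dimension at most $\dim M-8$, see \cite{Morgan}. We treat these boundaries together with the closed hypersurfaces.

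\begin{definition}
We call $\Sigma$ a \emph{stable hypersurface} if it is one of the following:
\begin{enumerate}[a)]
\item a closed, immersed, two-sided hypersurface of constant mean curvature, with $Q(\varphi)\geq0$ whenever $\int\varphi=0$;
\item the regular part of the boundary of an isoperimetric region.
\end{enumerate}
\end{definition}

Let $\hat\Sigma\to S^{m+1}\subset\K^{n+1}$ be the pull-back of $\Sigma$ by the Hopf fibration. It has dimension $m$. Functions on $\Sigma$ are identified with functions on $\hat\Sigma$ that are constant on the fibres, and this does not change their integrals.

\begin{lemma}
\label{L:cutoff}
Let $\Sigma$ be a stable hypersurface. Then $|A|\in L^2$, and $Q(\varphi)\geq 0$ for every bounded smooth $\varphi$ on $\Sigma$ with $|\nabla\varphi|\in L^2$ and $\int\varphi=0$. Moreover, $\int\dv Z=0$ for every smooth vector field $Z$ on $\hat\Sigma$ with $|Z|\in L^2$ and $\dv Z\in L^1$.
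\end{lemma}
\begin{proof}
Only case (b) needs an argument. There $Q\geq 0$ on compactly supported functions of mean zero. By \cite[Lemma 3.1]{MorganRitore}, there are compactly supported smooth functions $0\leq\eta_k\leq1$ on $\Sigma$ with $\eta_k\to1$ almost everywhere and $\int|\nabla\eta_k|^2\to0$.

Fix a compactly supported smooth $\rho$ with $\int\rho=1$. Apply $Q\geq0$ to $\eta_k-(\int\eta_k)\rho$. Fatou's lemma then gives $\sigma\in L^1$. The other two claims follow by letting $k\to\infty$ in $Q\big(\eta_k\varphi-(\int\eta_k\varphi)\rho\big)\geq0$ and in $\int\dv(\eta_kZ)=0$.
\end{proof}

In every integration by parts below, the vector field is bounded by a multiple of $1+|A|$, and its divergence by a multiple of $1+|A|^2$. So Lemma \ref{L:cutoff} applies, and we do not mention it again.

Let $x$ be the position vector of $\hat\Sigma$, and let $N$ also denote the horizontal lift of the unit normal. Then $N^*x=0$, and $N(x\lambda)=N(x)\lambda$ for every unit scalar $\lambda$. The shape operator $\hat A=-dN$ of $\hat\Sigma$ satisfies $\hat A(x\ii_j)=-N\ii_j$, and its compression to the horizontal space is $A$. Hence $\hat A$ has trace $h$, and $|\hat A|^2=|A|^2+2p$. It follows that
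\begin{equation}
\label{E:laplace}
\sigma=|\hat A|^2+m,\qquad \Delta x=-mx+hN,\qquad \Delta N=-|\hat A|^2N+hx .
\end{equation}
The matrices $xx^*$, $NN^*$ and $Nx^*$ are constant on the fibres. Define
\[ X=\int xx^*,\qquad F=\int NN^*,\qquad G=\int Nx^*. \]
Clearly $\tr X=\tr F=1$ and $\tr G=0$.

\begin{proposition}
\label{P:moments}
Let $\Sigma$ be a stable hypersurface with $h>0$. Then:
\begin{enumerate}[a)]
\item $hG=\mu X+F-qI$. In particular, $G$ is Hermitian.
\item $\int\sigma Nx^*=2mG+h(X-F)$.
\item $F$ is positive definite, and $GF^{-1}G\leq X$.
\end{enumerate}
\end{proposition}
\begin{proof}
The sum of $ee^*$ over a real orthonormal basis of $\K^{n+1}$ is $qI$. The sum over an orthonormal frame of $\hat\Sigma$ is therefore $qI-xx^*-NN^*$. Integrating by parts, $\int(\Delta x)x^*=X+F-qI$. By \eqref{E:laplace}, this is (a). In the same way, (b) follows from $\int(\Delta N)x^*=\int N(\Delta x)^*$.

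If $Fb=0$, then $N^*b\equiv0$, and so $x^*b\equiv0$ by the last equation in \eqref{E:laplace}. For $b\neq 0$ this defines a subsphere of codimension $q\geq2$, which cannot contain $\hat\Sigma$. Hence $F>0$. Finally, $X-GF^{-1}G=\int ww^*$ with $w=x-GF^{-1}N$.
\end{proof}

\begin{example}
\label{X:tube}
The lift of a tube around $\K P^1$ is $S^k(r_1)\times S^l(r_2)$, where $k=2q-1$ and $r_1^2+r_2^2=1$. It has
\[ h=l\frac{r_1}{r_2}-k\frac{r_2}{r_1},\qquad \sigma=\frac{k}{r_1^2}+\frac{l}{r_2^2}. \]
Functions that are constant on the fibres are even. Among even functions, the first non-zero eigenvalue of $-\Delta$ is the least of $\sigma$, $2(k+1)/r_1^2$ and $2(l+1)/r_2^2$. If $r_2^2/r_1^2=l/(k+2)$, then the least of these is $\sigma$, and the tube is stable. Its mean curvature is $2\sqrt{l/(2q+1)}$, which equals $h_0$ for $n\geq4$.
\end{example}

\section{Two consequences of stability}

In this section we compute $Q$ on our variations, and express the outcome in terms of $X$, $F$ and $G$. Throughout, $\Sigma$ is a stable hypersurface with $h>0$. The fields $\xi_j=N\ii_j$ are tangent to $\hat\Sigma$.

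\begin{proposition}
\label{P:square}
Let $u=tN+Cx$, where $t\in\R$ and $C$ is a constant square matrix over $\K$. Then $Nu^*$ is constant on the fibres, and
\[ Q(Nu^*)=\int |\nabla u|^2-m|u|^2-2\sum_{j=1}^p|\partial_{\xi_j}u|^2 . \]
\end{proposition}
\begin{proof}
Put $Y_j=\partial_{\xi_j}N=-\hat A\xi_j$. For a tangent vector $e$, the scalar $N^*\partial_eN$ is imaginary, and it equals
\[ \sum_j\scal{\xi_j,\partial_eN}\,\ii_j=\sum_j\scal{Y_j,e}\,\ii_j. \]
Expanding the derivative of $Nu^*$ therefore gives
\[ |\nabla(Nu^*)|^2=|\hat A|^2|u|^2+|\nabla u|^2+2\sum_j\scal{(\partial_{Y_j}u)\ii_j,u}. \]
Fix $j$ and drop it from the notation. Define $\beta(u,u')=\int\scal{(\partial_Yu)\ii,u'}$. Since $\sigma=|\hat A|^2+m$, it suffices to prove that $\beta(u,u)=-\int|\partial_\xi u|^2$.

Right multiplication by $\ii$ is skew-symmetric, and $\hat A$ is symmetric. Summing over an orthonormal frame, we get
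\[ \dv\xi=-\sum_e\scal{(\hat Ae)\ii,e}=0,\qquad
\dv Y=\sum_e\scal{(\partial_eN)\ii,\partial_eN}+\scal{\xi,\Delta N}=0 . \]
The second equation shows that $\beta$ is symmetric. Using the first one to integrate by parts along $\xi$, and noting that $\partial_\xi\xi=Y\ii$, we find
\begin{align*}
\beta(N,N)&=\int\scal{\hat AY,\xi}=-\int|Y|^2,\\
\beta(Cx,N)&=-\int\scal{C\partial_\xi N,\xi}=\int\scal{CN,Y\ii}=-\int\scal{C\xi,Y},\\
\beta(Cx,Cx)&=\int\scal{\partial_\xi(C\xi),Cx}=-\int|C\xi|^2 .
\end{align*}
Since $\partial_\xi u=tY+C\xi$, the result follows.
\end{proof}

\begin{proposition}
\label{P:stability}
Put $c=4m-\bar\sigma$.
\begin{enumerate}[a)]
\item For every $b\in\K^{n+1}$,
\[ h\scal{Gb,b}+2p\scal{Fb,b}-2h\scal{Gb,(X-F)b}\leq c\,|Gb|^2 . \]
In particular, $G$ is invertible.
\item Let $T=h\tr(FG^{-1}F)$. Then $\bar\sigma\geq 2m-T$, that is, $c\leq 2m+T$.
\end{enumerate}
\end{proposition}
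\begin{proof}
a) Apply Proposition \ref{P:square} with $t=0$ and $C=eb^*$, where $e$ is a constant unit vector. By \eqref{E:laplace},
\[ Q(Nx^*b)=-h\scal{Gb,b}-2p\scal{Fb,b}. \]
The function $Nx^*b-Gb$ has mean zero. So, by Proposition \ref{P:moments}(b),
\[ 0\leq Q(Nx^*b-Gb)=Q(Nx^*b)+2\scal{Gb,\,2mGb+h(X-F)b}-\bar\sigma|Gb|^2 , \]
which is the stated inequality. If $Gb=0$, it gives $\scal{Fb,b}\leq0$, and hence $b=0$.

b) Take $u=N+Cx$ with $C=-FG^{-1}$. Then $\int Nu^*=F+GC^*=0$. By Proposition \ref{P:square} and \eqref{E:laplace},
\begin{align*}
0\leq Q(Nu^*)&\leq\int|\nabla u|^2-m|u|^2\\
&=\bar\sigma-2m-2h\tr(CF)-h\tr(CGC^*)=\bar\sigma-2m+T. \qedhere
\end{align*}
\end{proof}

We record what these statements say about a unit eigenvector $b$ of $G$ with eigenvalue $g$. Put $\chi=\scal{Xb,b}$ and $f=\scal{Fb,b}$. Propositions \ref{P:moments}(a) and \ref{P:stability}(a) give
\begin{equation}
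\label{E:eigen}
hg=\mu\chi+f-q,\qquad hg(1-2\chi+2f)+2pf\leq cg^2 .
\end{equation}
The inequalities of Cauchy--Schwarz and Bessel give
\begin{equation}
\label{E:bessel}
\delta:=\chi f-g^2\geq0,\qquad \varepsilon:=1-\chi-f\geq 0 .
\end{equation}

\section{Stable hypersurfaces of large mean curvature}

In this section we prove Theorem \ref{MT:stable}. We keep the assumption that $\Sigma$ is a stable hypersurface with $h>0$. Since $G$ is invertible and traceless, it has a positive eigenvalue. We start with the case in which it has only one. Eigenvalues are counted with their multiplicity over $\K$.

\begin{proposition}
\label{P:one}
Suppose that $G$ has exactly one positive eigenvalue, and that $h^2>m/q$. Then $\Sigma$ lies in a geodesic sphere, and $N$ points towards its centre.
\end{proposition}
\begin{proof}
Work in an orthonormal eigenbasis of $G$. Let the first vector be $b$, with eigenvalue $g=g_1>0$. The other eigenvalues $g_i$ are negative and add up to $-g$. Hence $1/g_i+1/g_j\leq0$ whenever $i\neq j$, and
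\[ \frac Th=\sum_{i,j}\frac{|F_{ij}|^2}{g_i}\leq\frac{f^2}{g}-\sum_{i>1}\frac{F_{ii}^2}{|g_i|}\leq\frac{f^2-(1-f)^2}{g}=\frac{2f-1}{g}. \]
Inserting $c\leq 2m+T$ in \eqref{E:eigen}, we obtain
\begin{equation}
\label{E:one}
hg(1-\chi)+pf\leq mg^2 .
\end{equation}

Suppose that $hg\leq f$. As $1-\chi\geq f$, the left side of \eqref{E:one} is at least $hg(f+p)\geq qhgf$. The right side is at most $mgf/h$. This contradicts $qh^2>m$. Hence $hg>f$.

The first equation in \eqref{E:eigen} can be written $hg+p=m\chi-\varepsilon$. Thus \eqref{E:one} is equivalent to
\[ (hg-f)\varepsilon+m\delta\leq 0, \]
and so $\varepsilon=\delta=0$. The equality cases in \eqref{E:bessel} give $|x^*b|^2+|N^*b|^2\equiv1$ and $N^*b\equiv(g/\chi)\,x^*b$. Therefore $|x^*b|$ is constant on $\Sigma$, and it increases in the direction of $N$.
\end{proof}

For the other signatures, we diagonalize $F$ and $G$ simultaneously. This turns the matrix inequalities into scalar ones.

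\begin{lemma}
\label{L:scalar}
There are non-zero real numbers $\kappa_1\geq\cdots\geq\kappa_{n+1}$ and positive numbers $f_1,\ldots,f_{n+1}$ with the following properties. The number of positive $\kappa_i$ is the number of positive eigenvalues of $G$. For all $t>0$ and all $i$,
\begin{gather}
\sum_i f_i\,(t+1/\kappa_i)^2\leq 1+t^2, \label{E:mass}\\
t^2\,\frac Th+2t\leq\sum_{\kappa_i>0}\kappa_if_i\,(t+1/\kappa_i)^2, \label{E:T}\\
\kappa_i(hl+2p\mu\kappa_i)\leq f_i\big(2m\mu+\mu T+2h^2-2(\mu+1)h\kappa_i\big). \label{E:gap}
\end{gather}
Moreover, if $h\kappa_1\leq\mu$, then for all $i$,
\begin{equation}
\label{E:gram}
f_i(\kappa_i^2-h\kappa_i+\mu)\leq q\kappa_i^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $e_i$ be an orthonormal eigenbasis of $F^{1/2}G^{-1}F^{1/2}$, with eigenvalues $\kappa_i$. Put $w_i=F^{1/2}e_i$, $b_i=F^{-1/2}e_i$ and $f_i=|w_i|^2$. Then
\[ FG^{-1}F=\sum\kappa_iw_iw_i^*,\qquad F=\sum w_iw_i^*, \]
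\[ G=\sum\kappa_i^{-1}w_iw_i^*,\qquad GF^{-1}G=\sum\kappa_i^{-2}w_iw_i^*. \]
Taking traces, and using Proposition \ref{P:moments}(c), we get
\[ \sum f_i\kappa_i=T/h,\qquad \sum f_i=1,\qquad \sum f_i/\kappa_i=0,\qquad \sum f_i/\kappa_i^2\leq1 . \]
This gives \eqref{E:mass}. It also gives \eqref{E:T}, whose left side equals the sum on the right extended over all $i$.

Next, $Fb_i=w_i$, $Gb_i=w_i/\kappa_i$ and $\scal{w_i,b_i}=1$. By Proposition \ref{P:moments}(a),
\[ \mu\scal{w_i,(X-F)b_i}=hf_i/\kappa_i+q-(\mu+1)f_i . \]
Apply Proposition \ref{P:stability}(a) to $b_i$, multiply by $\mu\kappa_i^2$, and use $c\leq2m+T$. The result is \eqref{E:gap}.

Finally, parts (a) and (c) of Proposition \ref{P:moments} give
\[ \sum_i\frac{\kappa_i^2-h\kappa_i+\mu}{\kappa_i^2}\,w_iw_i^*\leq qI . \]
If $h\kappa_1\leq\mu$, then all the coefficients are positive. Each summand is then at most $qI$, which is \eqref{E:gram}.
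\end{proof}

Taking $t=\kappa_1$ in \eqref{E:mass} and \eqref{E:T}, we obtain
\begin{equation}
\label{E:top}
f_1\leq\frac{\kappa_1^2}{1+\kappa_1^2},\qquad T\leq h\Big(\kappa_1-\frac1{\kappa_1}\Big).
\end{equation}
The first inequality is strict if $\kappa_2>0$.

\begin{lemma}
\label{L:top}
If $h^2\leq(\mu-q)(\mu-p)$, then $\mu\kappa_1\geq h$ and $p\kappa_1^2+h\kappa_1\leq\mu-q$.
\end{lemma}
\begin{proof}
Insert \eqref{E:top} in \eqref{E:gap} for $i=1$. The resulting cubic inequality factors as
\[ (\mu\kappa_1-h)\big(p\kappa_1^2+h\kappa_1-(\mu-q)\big)\leq0 . \]
If $\mu\kappa_1\leq h$, then the second factor is at most $h^2(\mu+p)/\mu^2-(\mu-q)$, which is negative. So $\mu\kappa_1<h$ is impossible, and the second factor is non-positive in all cases.
\end{proof}

Note that $(\mu-q)(\mu-p)\geq 2\mu$, because $\mu\geq4q-1$.

\begin{lemma}
\label{L:crude}
If $G$ has at least two positive eigenvalues, then $h^2\leq(\mu-q)(\mu-p)$.
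\end{lemma}
\begin{proof}
We may assume that $h^2\geq2\mu$. Since $\tr X=1$, there is a unit eigenvector of $G$ with $g>0$ and $\chi\leq1/2$. By \eqref{E:eigen}, we have $hg<\mu\chi$ and $hg+p>\mu\chi-1$. Divide the inequality in \eqref{E:eigen} by $g^2$, and use $f\geq g^2/\chi$. This gives
\[ c\geq(1-2\chi)\frac{h^2}{hg}+\frac{2(hg+p)}{\chi}>(1-2\chi)\frac2\chi+2\mu-\frac2\chi=2\mu-4 . \]
Thus $\bar\sigma<2\mu$. Now \eqref{E:umbilic} gives $h^2<(\mu-q)(\mu+1-2p)\leq(\mu-q)(\mu-p)$.
\end{proof}

The next proposition is the sharp form of Lemma \ref{L:crude}. Its proof compares $\Sigma$ with the tube of Example \ref{X:tube}, for which $\kappa_1=\kappa_2=h/2$.

\begin{proposition}
\label{P:two}
If $G$ has at least two positive eigenvalues, then $h\leq h_0$.
\end{proposition}
\begin{proof}
Suppose that $h>h_0$. Put
\[ s=\frac h2,\qquad a=s+\frac1s,\qquad z_0=\frac{\mu-s^2}{qs},\qquad \Lambda=qs(\mu-2)=sl+p\mu s . \]
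By \eqref{E:h0}, our assumption means that $s>1$ and $z_0<2a$. Lemmas \ref{L:crude} and \ref{L:top} show that $\mu\kappa_1\geq2s$, and that \eqref{E:gram} holds.

For $i=1,2$, put $z_i=\kappa_i/f_i>0$. By \eqref{E:gram} and \eqref{E:gap}, both pairs $(\kappa,z)=(\kappa_i,z_i)$ satisfy
\begin{align}
qz&\geq\kappa+\mu/\kappa-2s, \label{E:a}\\
z(sl+p\mu\kappa)&\leq m\mu+\mu T/2+4s^2-2(\mu+1)s\kappa. \label{E:b}
\end{align}
Subtracting $\mu\kappa-2s$ times \eqref{E:a} from \eqref{E:b}, and dividing by $\mu$, gives
\begin{equation}
\label{E:e}
(s-\kappa)z\leq T/2-1-\kappa^2+2s/\kappa .
\end{equation}
This is legitimate if $\mu\kappa\geq2s$, or if equality holds in \eqref{E:a}.

\smallskip
\emph{Step 1: $\kappa_1\geq s$.} By \eqref{E:e} and the bound on $T$ in \eqref{E:top},
\[ (s-\kappa_1)(z_1-\kappa_1-1/\kappa_1)\leq 0. \]
The second factor is positive, because the first inequality in \eqref{E:top} is strict.

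\smallskip
\emph{Step 2: weights.} Define
\[ \alpha(\kappa)=\frac{(1+s\kappa)^2}{(1+s^2)\kappa},\qquad \omega_i=\frac{\alpha(\kappa_i)}{z_i},\qquad y_i=\kappa_i-s,\qquad \bar y=\omega_1y_1+(1-\omega_1)y_2 . \]
The function $\alpha$ is increasing on $[1/s,\infty)$, and $\alpha(s)=a$. Taking $t=s$ in \eqref{E:mass} and \eqref{E:T}, we get
\begin{equation}
\label{E:weights}
\omega_1+\omega_2\leq1,\qquad T/2\leq s^2-1+a\bar y .
\end{equation}
Therefore \eqref{E:b} implies
\begin{equation}
\label{E:b2}
z_i(\Lambda+p\mu y_i)\leq\Lambda z_0+\mu a\bar y-2(\mu+1)sy_i .
\end{equation}
We have $a\leq2s$, $\bar y\leq y_1$, $y_1\geq0$ and $p\mu/\Lambda\geq1/(2s)$. So \eqref{E:b2} for $i=1$ gives $z_1\big(1+y_1/(2s)\big)\leq z_0$. Since $z_1=\alpha(\kappa_1)/\omega_1\geq a/\omega_1\geq a$, we conclude that
\begin{equation}
\label{E:first}
\omega_1\geq\frac a{z_0}>\frac12,\qquad 0\leq ay_1\leq2s(z_0-a).
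\end{equation}

\smallskip
\emph{Step 3: $y_1+y_2\geq0$.} Suppose not. Write $\kappa=\kappa_2$, so that $s-\kappa>y_1\geq 0$. By \eqref{E:weights}, inequality \eqref{E:e} implies
\begin{equation}
\label{E:e2}
(s-\kappa)\big(z-s-\kappa-2/\kappa\big)\leq a\bar y .
\end{equation}

Assume first that $\mu\kappa\geq2s$. Then \eqref{E:e2} holds for $z=z_2$. Also,
\[ \bar y<(2\omega_1-1)(s-\kappa)\leq\big(1-2\alpha(\kappa)/z_2\big)(s-\kappa). \]
Hence $z_2^2-(s+\kappa+2/\kappa+a)z_2+2a\alpha(\kappa)<0$, that is,
\[ \big(z_2-2(s+1/\kappa)\big)\big(z_2-(\kappa+1/s)\big)<0 . \]
As $\kappa<s$, it follows that $z_2<2(s+1/\kappa)$. On the other hand, \eqref{E:a} gives $q\kappa z_2\geq\mu-s^2$, that is, $z_2\geq sz_0/\kappa$. By \eqref{E:weights} and \eqref{E:first},
\[ z_2-\alpha(\kappa)=(1-\omega_2)z_2\geq\omega_1z_2\geq\frac{1+s^2}{\kappa}. \]
The inequality of arithmetic and geometric means now gives
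\[ z_2\geq 2\sqrt{\alpha(\kappa)(1+s^2)/\kappa}=2(s+1/\kappa), \]
a contradiction.

Assume next that $\mu\kappa<2s$. Let $z=(\kappa+\mu/\kappa-2s)/q$, so that $z\leq z_2$. The pair $(\kappa,z)$ satisfies \eqref{E:b}, and it satisfies \eqref{E:a} with equality. So \eqref{E:e2} holds for this $z$. The two factors on its left side satisfy
\[ s-\kappa>s\Big(1-\frac2\mu\Big),\qquad z-s-\kappa-\frac2\kappa>\frac1s\Big(\frac{l\mu}{2q}-s^2\Big(2+\frac2\mu\Big)\Big). \]
The last expression is positive. Indeed, $z_0\geq a$ gives $s^2\leq(\mu-2)/3$, so that $s^2(2+2/\mu)<2\mu/3$, while $l/(2q)\geq3/4$. By \eqref{E:first}, the right side of \eqref{E:e2} is at most
\[ 2s(z_0-a)=\frac{2l}q+2-2s^2\Big(1+\frac1q\Big). \]
Combining these estimates, we obtain
\[ \frac{(\mu-6)l}{2q}+2s^2\Big(\frac1q+\frac1\mu\Big)<2 . \]
For $\C P^3$ the left side exceeds $\frac34+1+\frac27>2$. In all other cases its first term alone is at least $\frac{15}4$. This contradiction finishes Step 3.

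\smallskip
\emph{Step 4: conclusion.} We have $\omega_1>1/2$ and $y_1\geq y_2$, so Step 3 gives $\bar y\geq0$. Let
\[ \Theta(\kappa)=\alpha(\kappa)(sl+p\mu\kappa)=\frac{sl(1/\kappa+2s+s^2\kappa)+p\mu(1+s\kappa)^2}{1+s^2}. \]
Multiply \eqref{E:b2} by $\omega_1$ for $i=1$, and by $1-\omega_1\geq\omega_2$ for $i=2$. Adding the results,
\[ \Theta(\kappa_1)+\Theta(\kappa_2)\leq\Lambda z_0+\big(\mu a-2(\mu+1)s\big)\bar y\leq\Lambda z_0<2a\Lambda=2\Theta(s). \]
But $\Theta$ is convex on $(0,\infty)$ and increasing on $[s,\infty)$, and $\kappa_1+\kappa_2\geq2s$. Hence $\Theta(\kappa_1)+\Theta(\kappa_2)\geq2\Theta(s)$, a contradiction.
\end{proof}

\begin{theorem}
\label{T:dichotomy}
Let $\Sigma$ be a stable hypersurface with $h>0$.
\begin{enumerate}[a)]
\item If $h>h_0$, then $\Sigma$ lies in a geodesic sphere, and $N$ points towards its centre.
\item If $h\leq h_0$, then $\bar\sigma\geq\sigma_0$, where $\sigma_0=7m/5$ for $\K=\C$ and $\sigma_0=5m/3$ for $\K=\Hq$.
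\end{enumerate}
\end{theorem}
\begin{proof}
a) By Proposition \ref{P:two}, $G$ has exactly one positive eigenvalue. Proposition \ref{P:one} applies, because $h_0^2\geq m/q$. Indeed, this reads $\max\{4,\frac45(2n-3)\}\geq n$ for $\K=\C$, and $\max\{4,\frac49(4n-5)\}\geq n+\frac12$ for $\K=\Hq$. Both hold for all $n\geq3$.

b) We have $h^2\leq h_0^2\leq4m/(2q+1)\leq 2\mu$, so Lemma \ref{L:top} applies. It shows that $y=h\kappa_1/m$ satisfies
\[ \frac{p(2q+1)}4\,y^2+y\leq1 . \]
Thus $y\leq3/5$ for $q=2$, and $y\leq1/3$ for $q=4$. By Proposition \ref{P:stability}(b) and \eqref{E:top}, we have $\bar\sigma\geq2m-h\kappa_1=(2-y)m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:stable}]
Since $\sigma>0$, testing with locally constant functions shows that $\Sigma$ is connected. By Theorem \ref{T:dichotomy}(a), it covers a geodesic sphere. That sphere is simply connected, so the covering has one sheet. Optimality was shown in Example \ref{X:tube}.
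\end{proof}

\section{The isoperimetric profile}

For $v\in[0,1]$, let $I(v)\vol(M)$ be the least perimeter of a region of volume $v\vol(M)$. The function $I$ is continuous, and $I(v)=I(1-v)$.

We use the following standard fact, see \cite{BP, Bayle}. Let $\Omega$ be an isoperimetric region of volume fraction $v\in(0,1)$, and let $\epsilon>0$. Then there is a smooth function $\psi\geq I$, defined near $v$, with
\begin{equation}
\label{E:barrier}
\psi(v)=I(v),\qquad \psi'(v)=h,\qquad \psi''(v)\leq-\frac{\bar\sigma}{I(v)}+\epsilon .
\end{equation}
It is obtained by moving the boundary with normal speed $\eta_k$, where $\eta_k$ is a cut-off function as in Lemma \ref{L:cutoff} and $k$ is large. Since $\bar\sigma\geq m+2p$, it follows that $I$ is strictly concave, and that $h$ is a supergradient of $I$ at $v$.

\begin{proof}[Proof of Theorem \ref{MT:iso}]
For $t\geq0$, let $v(t)$ be the unique point of $[0,1/2]$ at which $I(v)-tv$ is maximal. Then $v(t)$ is non-increasing, and $v(0)=1/2$. Put $v_0=v(h_0)$.

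An isoperimetric region of volume fraction $0<v<v_0$ has $h>h_0$. By Theorem \ref{T:dichotomy}(a), its boundary lies in a geodesic sphere, and the inward normal points towards the centre. So the region is a geodesic ball. It remains to show that $v_0>1/5$ for $\K=\C$, and that $v_0>1/4$ for $\K=\Hq$.

An isoperimetric region of volume fraction $v\in(v_0,1/2)$ has $0<h<h_0$. By Theorem \ref{T:dichotomy}(b) and \eqref{E:barrier}, the inequality $I''\leq-\sigma_0/I$ holds on this interval in the barrier sense, and hence in the sense of distributions. So, for $0\leq t_2<t_1\leq h_0$,
\[ t_1-t_2\geq\int_{v(t_1)}^{v(t_2)}\frac{\sigma_0}{I(v)}\,dv . \]
Put $P(t)=I(v(t))$. It follows that $v$ and $P$ are Lipschitz on $[0,h_0]$, and that almost everywhere
\[ -v'\leq P/\sigma_0,\qquad P'=tv' . \]
Integrating, we obtain
\begin{equation}
\label{E:ode}
\frac12-v_0\leq\frac1{\sigma_0}\int_0^{h_0}P(t)\,dt,\qquad
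P(t)\leq I(v_0)\exp\Big(\frac{h_0^2-t^2}{2\sigma_0}\Big).
\end{equation}
We now bound $I$ from above by the perimeter of balls.

\smallskip
\emph{The case $\K=\C$.} Here $m=2n$. The ball of radius $r$ has volume fraction $v=\sin^{2n}r$, and therefore
\[ I(v)\leq mv\sqrt{v^{-1/n}-1}. \]
Suppose that $v_0\leq1/5$. Then $I(v_0)\leq I(1/5)\leq\frac m5\sqrt{5^{1/n}-1}$.

We claim that $h_0^2(5^{1/n}-1)\leq1.7^2$. For $n=3$, the left side is $4(5^{1/3}-1)<2.85$. For $n\geq4$, we have $h_0^2=\frac45(2n-3)$. The inequality $e^\tau-1\leq\tau/(1-\tau/2)$, valid for $0\leq\tau<2$, bounds the left side by $\frac85\log5<2.6$. This proves the claim, and so $h_0I(v_0)\leq0.34\,m$.

Next, $h_0^2/(2\sigma_0)\leq2/7$ and $e^{2/7}<4/3$. By convexity of the exponential,
\[ \int_0^{h_0}\exp\Big(\frac{h_0^2-t^2}{2\sigma_0}\Big)dt\leq h_0\int_0^1\Big(1+\frac{1-\tau^2}3\Big)d\tau=\frac{11}9h_0 . \]
Now \eqref{E:ode} gives
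\[ \frac12-v_0\leq\frac57\cdot\frac{11}9\cdot0.34<0.3, \]
which contradicts $v_0\leq1/5$.

\smallskip
\emph{The case $\K=\Hq$.} Here $m=4n+2$. The sphere of radius $r$ has area $2nm\sin^{4n-1}r\cos^3r\cdot\vol(M)$. With $\tau=\cos^2r$, we have
\[ \sin^{4n-1}r\cos^3r\leq \tau^{3/2}e^{-(4n-1)\tau/2}\leq\Big(\frac{3}{e(4n-1)}\Big)^{3/2}. \]
Moreover, $h_0\leq\frac23\sqrt{4n-3}$ and $16n^2(4n-3)\leq(4n-1)^3$. Therefore
\[ h_0\max I\leq\frac m3\Big(\frac3e\Big)^{3/2}<0.4\,m . \]
The first inequality in \eqref{E:ode} gives $\frac12-v_0\leq\frac35\cdot0.4<\frac14$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC:FK}]
Let $\varphi\geq0$ be a smooth function with compact support in $\Omega$. Let $\varphi^\star$ be the radial non-increasing function whose superlevel sets are concentric balls with the same volumes as those of $\varphi$. It has the same $L^2$ norm as $\varphi$. Theorem \ref{MT:iso} applies to every set $\{\varphi>t\}$ with $t>0$, and $|\nabla\varphi^\star|$ is constant on each of the concentric spheres. The coarea formula and the Cauchy--Schwarz inequality therefore show, as in Euclidean space, that the Dirichlet integral of $\varphi^\star$ is at most that of $\varphi$. Taking the infimum of the Rayleigh quotient over $\varphi$ finishes the proof.
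\end{proof}

\end{document}
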